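\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{assumption}{Assumption}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cV}{\mathcal V}
\newcommand{\dG}{\mathrm d\Gamma}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\sq}{\mathsf q}
\newcommand{\spp}{\mathsf p}

\title[On Lenard--Balescu thermalization]{On Lenard--Balescu thermalization for a tagged particle in a mean-field gas with vanishing friction}
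\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We derive the linear Lenard--Balescu equation, with its dielectric screening and on the kinetic time scale $t\sim N$, for a Newtonian tagged particle in an interacting mean-field gas on the torus. The dimension and the size of the interaction are arbitrary. The gas is coupled to a thermostat whose friction $\nu$ may vanish at any rate such that $N\nu\to\infty$. This threshold is sharp: for a class of smooth potentials, if all particles have friction $\kappa/N$, the Lenard--Balescu prediction is false for every $\kappa>0$ outside a discrete set. Both results come from time-integrated estimates on the Fokker--Planck semi-group of the whole system.
\end{abstract}

\maketitle

\section{Introduction and results}

\subsection{Presentation of the model}

Fix $d\ge1$ and give $\T^d=(\R/2\pi\mathbb Z)^d$ its normalised measure. We study a tagged particle, labelled $0$, in a bath of $n\approx N$ particles. For $0\le j\le n$, the equations of motion are
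\begin{equation}\label{sde}
\left\{\begin{aligned}
&dX_j=V_j\,dt,\\
&dV_j=-\frac\lambda N\sum_{l=0}^n\nabla W(X_j-X_l)\,dt-\nu_jV_j\,dt+\sqrt{2\nu_j}\,dB_j .
\end{aligned}\right.
\end{equation}
Here the $B_j$ are independent Brownian motions, $0<\lambda\le1$ is a coupling constant, and
\[
\nu_1=\dots=\nu_n=\nu>0,\qquad \nu_0=\kappa/N,\quad\kappa\ge0 .
\]
When $\kappa=0$, the tagged particle obeys Newton's law exactly.

\begin{assumption}\label{ass}
The potential $W(x)=\sum_{k\in\mathbb Z^d\setminus\{0\}}\hat W_ke^{ik\cdot x}$ is $C^\infty$, and $\hat W_k=\hat W_{-k}\ge0$.
\end{assumption}

We set $w_k=\lambda\hat W_k$ and $\hat k=k/|k|$. We denote by $M$ and $\gamma$ the standard Gaussian densities on $\R^d$ and on $\R$. The dynamics preserves the grand canonical Gibbs probability measure $\mu_N$, whose density on configurations with $n$ bath particles is proportional to
\[
\frac{N^n}{n!}\,e^{-\Phi}\prod_{j=0}^nM(v_j),\qquad \Phi=\frac\lambda{2N}\sum_{j,l=0}^nW(x_j-x_l).
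\]
Start from the probability $g(v_0)\mu_N$, and let $f_N(t)$ be the density of $V_0(t)$. The theory of Lenard \cite{Len} and Balescu \cite{Bal} predicts that $f_N(N\tau)$ converges to the solution of
\begin{equation}\label{LB}
\partial_\tau f=\operatorname{div}\big((\kappa+D(v))(\nabla f+vf)\big),\qquad f(0)=gM,
\end{equation}
where the diffusion matrix and the dielectric function are
\begin{equation}\label{defD}
D(v)=\pi\sum_{k\ne0}\frac{k\otimes k}{|k|}\,\frac{w_k^2\,\gamma(\hat k\cdot v)}{|\varepsilon_k(\hat k\cdot v)|^2},
\qquad
\varepsilon_k(y)=1+w_k\int_0^\infty te^{ity-t^2/2}\,dt .
\end{equation}

The justification of \eqref{LB} is a long-standing problem, see \cite{DSR,DLB,BLB}. Without friction and for small interactions, Duerinckx and Saint-Raymond \cite{DSR} identified the right-hand side of \eqref{LB} at times $t\sim N^r$, $r<1/18$, when the distribution has not yet moved. A consistency result away from equilibrium is given in \cite{Due}.

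The time scale $t\sim N$ has been reached for two simplified models. Bodineau and Le Bris \cite{BLB} treat, without noise, a bath whose particles do not interact with each other. Duerinckx and Le Bihan \cite{DLB} treat a truncated model hierarchy on $\R^d$. They need a velocity diffusion $\kappa/N$ with $\kappa$ large, and a dimension which grows with the order of truncation. Screening is absent from both models, so that their limit is the linear Landau equation. Resonances are pointed out as an obstacle in \cite{DSR}, and they are the reason why the torus is avoided in \cite{DLB}. Here we treat the full system \eqref{sde} and keep the screening.

Let $P_t^N$ be the Markov semi-group of \eqref{sde}. A function $\phi(v)$ is identified with $\phi(v_0)$, which embeds $L^2(M)$ isometrically in $L^2(\mu_N)$. We put
\[
L\phi=\nabla^*\big((\kappa+D)\nabla\phi\big),\qquad \nabla^*F=v\cdot F-\operatorname{div}F,
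\]
so that $f(\tau)=Me^{-\tau L}g$. The $|\varepsilon_k|$ are bounded below (Lemma~\ref{landau}). Hence $-L$ generates a diffusion given by a stochastic equation whose coefficients have bounded derivatives of all orders. In particular $e^{-\tau L}$ acts on $C_b^\infty(\R^d)$, with bounds locally uniform in $\tau$.

\subsection{Main results}

Our main theorem needs no smallness of the interaction.

\begin{theo}\label{thm1}
Let $d\ge1$ and let $W$ satisfy Assumption~\ref{ass}. Let $\kappa\ge0$, $\tau_*>0$ and $\phi\in C_b^\infty(\R^d)$. There is $C>0$ such that, for all $N\ge1$ and $1/N\le\nu\le1$,
\[
\sup_{0\le\tau\le\tau_*}\big\|P^N_{N\tau}\phi-e^{-\tau L}\phi\big\|_{L^2(\mu_N)}\le C\big((N\nu)^{-1/2}+\nu^{1/6}\big).
\]
\end{theo}

The condition $N\nu\to\infty$ cannot be dropped. Call $\kappa>0$ \emph{admissible} if, for $\nu=\nu_0=\kappa/N$, the law $f_N(N\tau)$ converges weakly to the solution $f(\tau)$ of \eqref{LB}, for all $\tau\ge0$ and all initial densities $g\in C_b^\infty$. For this choice of frictions, define
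\[
\Gamma_N(\kappa)=\kappa\int_0^\infty e^{-\kappa\tau}\,\mathbb E_{\mu_N}\big[V_0(N\tau)\cdot V_0(0)\big]\,d\tau ,
\]
and let $\Gamma(\kappa)$ be the same quantity for the stationary diffusion generated by $-L$. Finally set
\[
\mathsf e(W)=\frac\pi{\sqrt3}\sum_{k\ne0}\ \sum_{k'\in(0,\infty)k\,\cap\,\mathbb Z^d}|k|\,|k'|\,\hat W_k\hat W_{k'}\hat W_{k+k'}^2 .
\]
This number is positive as soon as $\hat W_k\hat W_{2k}\neq0$ for some $k$.

\begin{theo}\label{thm2}
Let $d\ge1$, let $W$ satisfy Assumption~\ref{ass}, and let $\nu=\nu_0=\kappa/N$. There is $C=C(W)$ such that, whenever $\delta:=\lambda/\sqrt\kappa\le1$,
\begin{equation}\label{expan}
\limsup_{N\to\infty}\Big|\Gamma_N(\kappa)-\Gamma(\kappa)-\frac{\delta^4}4\mathsf e(W)\Big|\le C(\delta^5+\lambda).
\end{equation}
If $\mathsf e(W)>0$ and $\lambda$ is small enough, the set of admissible $\kappa$ has no accumulation point in $(0,\infty)$. In particular, \eqref{LB} fails for arbitrarily small values of $\kappa$.
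\end{theo}

Neither theorem covers the purely Hamiltonian case $\nu=\kappa=0$. Theorem~\ref{thm2} is due to echoes between collinear wave vectors, and says nothing about the whole space. That such couplings may affect quasilinear diffusion was argued in plasma physics by Dupree \cite{Dup} and by Adam, Laval and Pesme \cite{ALP}.

Our starting point is an idea of H\'erau and Thomann \cite{HT} for the Vlasov--Poisson--Fokker--Planck system. They view the force term $E\cdot\nabla_v$ as a perturbation of a linear Fokker--Planck flow, measure the density and the field in two separate norms, and recover the lost derivative by integrating sharp semi-group bounds in time. We apply this scheme to the law of the whole system, with $E$ the fluctuating field. The main new point is Proposition~\ref{key}. It shows that the square of a suitable field norm has a bounded integral over times of order $N$, without truncating the hierarchy of correlations.

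We also borrow several classical tools: positive commutators \cite{Kato}, coherent states and Bogoliubov transformations from the theory of bosons \cite{Hepp,RS}, and perturbed test functions \cite{PSV}. The role of the time scale $\nu^{-1/3}$ in damping echoes is known from \cite{Bed}, and it is used in \cite{DLB}.

Theorem~\ref{thm1} gives thermalization, uniformly in time.

\begin{coro}\label{cor}
Assume that $\nu\to0$ and $N\nu\to\infty$, and let $g\in L^2(M)$. Then the finite-dimensional laws of $\tau\mapsto V_0(N\tau)$ converge to those of the diffusion generated by $-L$. If moreover $\{k:\hat W_k>0\}$ spans $\R^d$, then
\[
\sup_{\tau\ge0}\|f_N(N\tau)-f(\tau)\|_{L^1}\longrightarrow0 ,
\]
and $f_N(t_N)\to M$ in $L^1$ whenever $t_N/N\to\infty$.
\end{coro}

\subsection{Notations and plan of the paper}

Scalar products are linear in their second argument, and $\la\eta\ra=(1+|\eta|^2)^{1/2}$. Constants $c,C>0$ may depend on $d$ and $W$, but not on $N$, $\nu$, $\lambda$ or $k$. We write $h=N^{-1/2}$.

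Section~\ref{s2} contains the one-particle estimates. In Section~\ref{s3} we rewrite the system in terms of fluctuations and prove the bound on the field. Theorems~\ref{thm1} and~\ref{thm2} are proved in Sections~\ref{s4} and~\ref{s5}.

\section{Semi-group estimates}\label{s2}

On $L^2(\T^d\times\R^d)$ we use
\[
m=M^{1/2},\quad m_k=e^{ik\cdot x}m,\quad b=\nabla_v+\tfrac v2,\quad \Lambda=(1-\Delta_v)^{1/2},\quad T=v\cdot\nabla_x .
\]
Let $\Pi$ be the projection on the non-zero Fourier modes in $x$, and let
\[
J=1+\sum_{k\ne0}(J_k-1)|m_k\ra\la m_k|,\qquad J_k=(1+w_k)^{1/2}.
\]
The skew-adjoint operator $JTJ$ is a symmetrised form of the linearised Vlasov operator. On functions $e^{\pm ik\cdot x}f(v)$ it acts as $\pm i|k|H_k$, where
\[
H_k=JuJ,\qquad u=\hat k\cdot v,
\]
and where $J$ now stands for $1+(J_k-1)|m\ra\la m|$ on $L^2(\R^d)$. The first lemma is linear Landau damping, in the Volterra form of \cite{MV}.

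\begin{lemm}\label{landau}
We have $|\varepsilon_k|\ge c$ on $\R$. Moreover:

$(i)$ For $f\in L^2(\R^d)$ and $t\ge0$, set $O f(t)=\la m,J^{-1}e^{-itH_k}Jf\ra$ and $O_0f(t)=\la m,e^{-itu}f\ra$. Then $Of=O_0f+\mathsf r*O_0f$, with $|\mathsf r(t)|\le Ce^{-ct}$.

$(ii)$ The function $c_k(t)=\la m,e^{-itH_k}m\ra$ is real and $O(e^{-ct})$. Its transform $\hat c_k(y)=\int_0^\infty e^{ity}c_k(t)\,dt$ satisfies
\begin{equation}\label{rec}
\re\hat c_k(y)=\pi(1+w_k)\gamma(y)\,|\varepsilon_k(y)|^{-2}.
\end{equation}

$(iii)$ For $t\geq0$ we have $e^{-itH_k}m=e^{-itu}(s_k^\infty+s_k(t))$. Each Schwartz semi-norm of $s_k^\infty$ is $O(1)$, and each one of $s_k(t)$ is $O(e^{-ct})$.
\end{lemm}

\begin{proof}
The function $f(t)=J^{-1}e^{-itH_k}Jf$ solves $\partial_tf=-iu(f+w_k\rho\,m)$ with $\rho=Of$. Duhamel's formula gives
\[
\rho+w_k(te^{-t^2/2})*\rho=O_0f .
\]
The symbol of this equation is the entire function $\varepsilon_k$, which is $1+O(|y|^{-2})$ in $\{\operatorname{Im}y\ge-1\}$. With $Z(y)=\int_0^\infty e^{ity-t^2/2}dt$ we have $\varepsilon_k=1+w_k(1+iyZ)$, and $\re Z=\pi\gamma$ on $\R$. Thus $\operatorname{Im}\varepsilon_k=\pi w_ky\gamma$ on $\R$ and $\varepsilon_k(0)=1+w_k$, so that $\varepsilon_k(\R)$ avoids $(-\infty,0]$. By the argument principle, and since $w_k$ stays in a compact set, $|\varepsilon_k|\ge c$ in $\{\operatorname{Im}y\ge-c\}$. Inverting the transform of $1/\varepsilon_k-1$ gives $(i)$.

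Taking $f=m$ gives $c_k=Om$ and $\hat c_k=Z/\varepsilon_k$. Since $\re(Z\bar\varepsilon_k)=(1+w_k)\re Z$, we obtain $(ii)$. Point $(iii)$ follows from
\[
e^{-itH_k}m=J_k^{-1}e^{-itu}\Big(1-iw_ku\int_0^te^{isu}c_k(s)\,ds\Big)m+(1-J_k^{-1})c_k(t)m.\qedhere
\]
\end{proof}

We now turn this decay into a positive commutator.

\begin{prop}\label{Q}
There is a bounded self-adjoint operator $Q=\Pi Q\Pi$, commuting with translations in $x$, such that $\Lambda Q\Lambda^{-1}$ and $\Lambda^{-1}Q\Lambda$ are bounded and, for all Schwartz $f$,
\[
\|bQf\|\le C(\|bf\|+\|f\|),\qquad 2\re\la Qf,JTJf\ra\ge\|\Lambda^{-1}\Pi f\|^2 .
\]
\end{prop}

\begin{proof}
We work in a mode $k\ne0$. Let $\eta$ be the variable dual to $v$, and let $Q_0$ be the multiplier $\arctan(\hat k\cdot\eta)$. Since $iu=-\hat k\cdot\nabla_\eta$, we have $2\re\la Q_0f,iuf\ra\ge\|\Lambda^{-1}f\|^2$. Therefore
\[
2\re\la Q_0f,iuJ^2f\ra\ge\tfrac12\|\Lambda^{-1}f\|^2-C_1|\la m,f\ra|^2 .
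\]
View $O$ as a map into $L^2(\R_+)$, and set $Q_1=O^*O$. From $O(iuJ^2f)=-(Of)'$ we get $2\re\la Q_1f,iuJ^2f\ra=|\la m,f\ra|^2$. Since $J^{\pm1}$ is bounded on $H^{-1}$, the operator
\[
Q=C_2|k|^{-1}J^{-1}(Q_0+C_1Q_1)J^{-1}
\]
satisfies the last inequality of the statement when $C_2$ is large.

The mapping properties are clear for $J^{-1}$. They hold for $Q_0$, which commutes with $\nabla_v$ and has a bounded commutator with $v$. By Plancherel's theorem in $u$, $O_0$ maps $H^s$ into $L^2(\la t\ra^{2s}dt)$ for $s=0,1$. Likewise $O_0^*\rho=m\int_0^\infty e^{itu}\rho\,dt$ maps $L^2(\la t\ra^2dt)$ into $\{f:\nabla f,\ \la v\ra f\in L^2\}$. Convolution by $\mathsf r$ and its adjoint preserve these weighted spaces. Hence $Q_1$ is bounded on $L^2$, and from $H^1$ into the domain of $b$. The bound on $H^{-1}$ follows by duality.
\end{proof}

Finally we build an approximate resolvent in the presence of a weak diffusion. For $y\in\R$ and $0<\nu\le2$, define two functions of $v$ by
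\[
\chi_k(y)=\frac1{|k|}\int_0^\infty e^{-\frac{\nu t^3}{3|k|}}e^{ity}e^{-itH_k}m\,dt,\qquad
r_k(y)=\big(i|k|(H_k-y)+\nu b^*b\big)\chi_k(y)-m .
\]

\begin{lemm}\label{corr}
Let $\partial=\hat k\,\partial_y+\nabla_v$. For $j=0,1$, uniformly in $y$,
\[
\|\partial^j\chi_k\|+\|\nabla_{y,v}\partial^j\chi_k\|\le C\nu^{-1/2},\qquad\|\Lambda^{-1}\partial^jr_k\|\le C\nu^{2/3}.
\]
Moreover, with remainders measured in $C_b^\infty(\R_y)$,
\begin{equation}\label{moments}
|k|\la m,\chi_k\ra=\hat c_k+O(\nu),\qquad |k|J_k\la um,\chi_k\ra=y\hat c_k-i+O(\nu).
\end{equation}
\end{lemm}

\begin{proof}
Write $\beta=e^{-\nu t^3/(3|k|)}$ and $s=s_k^\infty+s_k(t)$. The derivative $\partial$ commutes with $e^{it(y-u)}$, and $\nabla_{y,v}$ produces at most one factor $t$. In the first bound, the contribution of $s_k(t)$ is $O(1)$. That of $s_k^\infty$ is at most $C|k|^{-1}\|\la t\ra\beta\|_{L^2}$, by Plancherel's theorem in $u$. Next, an integration by parts in $t$ gives
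\[
r_k=\frac\nu{|k|}\int_0^\infty\beta e^{ity}(b^*b-t^2)(e^{-itu}s)\,dt=\frac\nu{|k|}\int_0^\infty\beta e^{it(y-u)}\big(2it\,\hat k\cdot\nabla s+b^*bs\big)\,dt,
\]
and we use $\|\Lambda^{-1}(e^{-itu}f)\|\le C\la t\ra^{-1}\|\Lambda f\|$.

Since $H_km=J_kum$, we have $J_k\la um,e^{-itH_k}m\ra=ic_k'(t)$. This function decays rapidly by Lemma~\ref{landau}$(iii)$. Together with $|1-\beta|\le\nu t^3$, this gives \eqref{moments}.
\end{proof}

\section{Intermediate results}\label{s3}

\subsection{The equation for the fluctuations}

Multiplication by the square root of the Gibbs density identifies functions in $L^2(\mu_N)$ which are symmetric in the bath variables with vectors of $L^2\otimes\mathcal F$. Here $\mathcal F$ is the symmetric Fock space over $L^2=L^2(\T^d\times\R^d)$. The semi-group $P_t^N$ becomes $e^{-tK^*}$, where
\[
K=\cA_0-ih^2\sum_kw_k\varrho_kF_k+\nu_0S_0+\nu S,
\]
with $\cA_0=\sum_{j\ge0}v_j\cdot\nabla_{x_j}$, $S_0=b_0^*b_0$, $S=\sum_{j\ge1}b_j^*b_j$, and
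\[
\varrho_k=\sum_{j\ge0}e^{-ik\cdot x_j},\qquad F_k=\sum_{j\ge0}e^{ik\cdot x_j}k\cdot\nabla_{v_j}.
\]
Let $\cH$ be the subspace of vectors invariant under a common translation of all positions, and let $\sigma$ be the reflection of all positions. Let $\cS$ be the Fr\'echet space of vectors of $\cH$ in the domain of all powers of $\sum_{j\ge0}(1-\Delta_{x_j}+b_j^*b_j)$.

We denote by $a^*(f)$ and $a(f)$ the creation and annihilation operators on $\mathcal F$, and by $a^\#(f)$ either of them. We write $\dG(B)=\sum_{j\ge1}B_j$ and
\[
\sq(f)=a^*(f)+a(\bar f),\qquad\spp(f)=a^*(f)-a(\bar f),\qquad n_k=k\cdot\nabla_vm_k=\tfrac i2Tm_k .
\]
Let $U_1=e^{\sqrt N\spp(m)}$ be the Weyl operator. Let $U_2$ be the Bogoliubov transformation which dilates each Gaussian variable $\sq(m_k)$. It exists because $J-1$ is trace class. Thus
\[
U_1^*a(f)U_1=a(f)+\sqrt N\la f,m\ra,\quad U_2^*\sq(f)U_2=\sq(J^{-1}f),\quad U_2^*\spp(f)U_2=\spp(Jf).
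\]
Both operators commute with translations and with $\sigma$. They preserve $\cS$, since $w_k$ decays rapidly. We set $U=U_1U_2$ and $\cK=U^*KU$. After this conjugation, the particles of $\mathcal F$ are called \emph{excitations}.

Put $\tilde\varrho_k=U_2^*\varrho_kU_2$ and $\tilde F_k=U_2^*F_kU_2$, and call the functions $m_l$ and $v^\alpha m_l$, $l\in\mathbb Z^d$, \emph{elementary}. We have
\[
U_2^*a^*(f)U_2=a^*(f)+\sum_{l\neq0}\la m_l,f\ra\big(O(w_l)a^*(m_l)+O(w_l)a(m_{-l})\big).
\]
Hence $\tilde\varrho_k-\varrho_k$ and $\tilde F_k-F_k$ are sums of monomials $a^\#(f)a^\#(f')$ with $f,f'$ elementary. Their coefficients decay rapidly in $l$, and the sum of their moduli is at most $C\lambda|k|$.

\begin{lemm}\label{gen}
We have
\[
\cK=\cA+\nu_0S_0+\nu S+h(\cC^+-\cC^-)+h^2\cD,
\]
where $\cA=v_0\cdot\nabla_{x_0}+\dG(JTJ)$, $\cD=-i\sum_kw_k\tilde\varrho_k\tilde F_k$, and
\begin{align*}
\cC^+&=-i\sum_kw_k\big(J_k^{-1}a^*(m_{-k})\tilde F_k+a^*(n_k)\tilde\varrho_k\big),\\
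\cC^-=(\cC^+)^*&=i\sum_kw_k\big(J_k^{-1}\tilde F_{-k}\,a(m_{-k})+\tilde\varrho_k\,a(n_{-k})\big).
\end{align*}
The operators $\cA$ and $\cD$ are skew-symmetric, and $\cA,\cC^\pm,\cD$ anticommute with $\sigma$.
\end{lemm}

\begin{proof}
Since $bm_k=0$ and $Tm=0$, the operator $S$ commutes with $U_1$ and $U_2$, and $\cA_0$ commutes with $U_1$. Conjugation by $U_1$ turns $\varrho_k$ into $\varrho_k+h^{-1}\sq(m_{-k})$, and $F_k$ into $F_k+h^{-1}\spp(n_k)$.

For a real skew-adjoint operator $B$ and an orthonormal basis $(e_\alpha)$ of real functions, $\dG(B)=\frac12\sum\spp(Be_\alpha)\sq(e_\alpha)$. Apart from $v_0\cdot\nabla_{x_0}$, the skew terms of order $h^0$ are therefore
\[
\dG(T)+\frac12\sum_kw_k\,\spp(Tm_k)\sq(m_{-k})=\frac12\sum_\alpha\spp(TJ^2e_\alpha)\sq(e_\alpha).
\]
Conjugation by $U_2$ turns this into $\dG(JTJ)$.

The term of order $h$ is $-i\sum w_k(J_k^{-1}\sq(m_{-k})\tilde F_k+\tilde\varrho_k\spp(n_k))$. It differs from $\cC^+-\cC^-$ by a sum of commutators, which is linear in the $a^\#$ and does not act on the tagged particle. This difference commutes with translations, so it only involves functions independent of $x$, and it commutes with $\sigma$. But $\sigma$ changes $(m_k,n_k,\varrho_k,F_k)$ into $(m_{-k},-n_{-k},\varrho_{-k},-F_{-k})$. Thus the difference also anticommutes with $\sigma$, and it vanishes. The same rule, together with $\varrho_k^*=\varrho_{-k}$, $F_k^*=F_{-k}$ and $[\varrho_k,F_k]=0$, gives the last assertions.
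\end{proof}

Let $\cS_0\subset\cS$ consist of the vectors $U^*(\Psi\sqrt{\mu_N})$, where $\Psi$ is symmetric, translation invariant, of class $C_b^\infty$, and zero for large $n$. This space is dense in $\cH$. It is stable under $e^{-t\cK}$, by the smoothness of the stochastic flow. It is therefore a core for $\cK$.

\subsection{The equilibrium state}

Let $\Omega_h=U^*\sqrt{\mu_N}$, and let $\Omega_0$ be the tensor product of $m(v_0)$ with the vacuum. Both are even under $\sigma$.

\begin{lemm}\label{eq}
The family $h^{-1}(\Omega_h-\Omega_0)$, $0<h\le1$, is bounded in $\cS$.
\end{lemm}

\begin{proof}
We use the Kac--Siegert representation $e^{-\Phi/2}=\mathbb E\,e^{ih\sum_j\zeta(x_j)}$. Here $\zeta$ is the real centred Gaussian field with covariance $\lambda W/2$. It is smooth and has zero average. Since $\sqrt{\mu_N}$ is a positive multiple of $e^{-\Phi/2}U_1\Omega_0$, the vector $U_2\Omega_h$ is a positive multiple of the expectation of
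\[
U_1^*e^{ih\sum_j\zeta(x_j)}U_1\Omega_0=\exp\Big(ih\zeta(x_0)+\int_{\T^d}\frac{e^{ih\zeta}-1}{h^2}+a^*\Big(\frac{e^{ih\zeta}-1}h\,m\Big)\Big)\Omega_0 .
\]
As $\int\zeta=0$, this normalised coherent state is smooth in $h\in[0,1]$ with values in $\cS$. The semi-norms of its derivatives are bounded by polynomials in the $C^j$ norms of $\zeta$, so its expectation is smooth too. At $h=0$ this expectation equals
\[
\mathbb E\,e^{i\sq(\zeta m)}\Omega_0=\exp\Big(-\frac14\sum_kw_k|\sq(m_k)|^2\Big)\Omega_0,
\]
which is a positive multiple of $U_2\Omega_0$. It remains to normalise.
\end{proof}

\subsection{Estimates on the interaction terms}

Let $\cN$ be the number of excitations plus one, and let $(l_j,\eta_j)$ be dual to $(x_j,v_j)$. Regularity and field are measured by
\[
|\psi|_+=\Big\|\Big(\sum_{j\ge0}\la\eta_j\ra^2\Big)^{1/2}\hat\psi\Big\|,\qquad
|\psi|_-=\Big\|\Big(\sum_{j\ge1}\mathbf 1_{l_j\ne0}\la\eta_j\ra^{-2}\Big)^{1/2}\hat\psi\Big\| .
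\]
By the Cauchy--Schwarz inequality,
\begin{equation}\label{ann}
\|a^\#(f)\psi\|\le\|f\|\,\|\cN^{1/2}\psi\|,\qquad\|a(\Pi f)\psi\|\le\|\Lambda f\|\,|\psi|_- .
\end{equation}
Let $\psi^\perp$ be the part of $\psi$ on which some $l_j$, $j\ge1$, is non-zero. If $\psi\in\cH$, then $\psi-\psi^\perp$ does not depend on the positions. In particular, $\psi=\psi^\perp$ when $\psi$ is odd under $\sigma$. We have
\begin{equation}\label{poinc}
\|\psi^\perp\|^2\le|\psi|_-|\psi|_+,\qquad\|\psi^\perp\|\le\|S^{1/2}\psi^\perp\|+C|\psi|_- .
\end{equation}
The second bound comes from $1\le b^*b+|m\ra\la m|\le b^*b+C\Lambda^{-2}$ on $L^2(\R^d)$.

When $\kappa=0$, the dissipation does not control $\nabla_{v_0}$. We make up for this with a weight suggested by Galilean invariance. For $2\le R\le\infty$, let
\[
\omega=\cN^{-4}\Big\la\frac{\eta_0+\eta_1+\cdots}{R\,\cN}\Big\ra^{-1},\qquad B_\omega=\omega B\omega^{-1}.
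\]
We have $|\eta_0|\le|\sum_{j\ge0}\eta_j|+\sum_{j\ge1}|\eta_j|$, and $\sum_{j\ge1}|\eta_j|^2\le S+d\,\cN$ as quadratic forms. Hence
\begin{equation}\label{plus}
|\cN^3\omega\psi|_+\le C\big(\|\psi\|+\|S^{1/2}\psi\|+\min(R\|\psi\|,\|b_0\psi\|)\big).
\end{equation}

\begin{lemm}\label{bounds}
Let $s\in\R$. For $\psi,\psi'\in\cS$, uniformly in $R$,
\begin{align}
|\la\psi',\cC_\omega^+\psi\ra|+|\la\psi,\cC^-_\omega\psi'\ra|&\le C_s\lambda\,|\cN^{-s}\psi'|_-\,|\cN^{s+1}\psi|_+,\label{bC}\\
\|\cN^s\cD_\omega\psi\|&\le C_s\lambda\,|\cN^{s+2}\psi|_+,\label{bD}\\
|\la\psi',(\cA_\omega-\cA)\psi\ra|&\le CR^{-1}|\cN^{-1}\psi'|_-\,|\psi|_- .\label{bA}
\end{align}
The first two bounds also hold for $\cC^\pm$ and $\cD$ themselves.
\end{lemm}

\begin{proof}
Adding or removing an excitation of frequency $\eta_*$ changes $\omega^{\pm1}$ by a factor at most $C\la\eta_*\ra$. In Fourier variables, the kernel of $\omega^{\pm1}a^\#(f)\omega^{\mp1}$ is thus dominated by that of $a^\#(f')$, where $\hat f'=C\la\eta\ra|\hat f|$. All our norms depend only on $|\hat\psi|$. So for elementary $f$, the bounds \eqref{ann} survive conjugation by $\omega^{\pm1}$, up to a constant.

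The operators $\varrho_k$ and $F_k$ commute with $\omega$. It follows that
\[
\|\omega^{\pm1}\tilde\varrho_k\omega^{\mp1}\psi\|\le C|k|\,\|\cN\psi\|,\qquad\|\omega^{\pm1}\tilde F_k\omega^{\mp1}\psi\|\le C|k|\,|\cN\psi|_+ .
\]
Each factor changes $\cN$ by at most two, so powers of $\cN$ can be moved across it. This gives \eqref{bD}. For \eqref{bC}, we let the factor $a(m_{\pm k})$ or $a(n_{\pm k})$ act on $\psi'$ and use the second bound in \eqref{ann}. The same argument applies without $\omega$.

On $\cH$ we have $\sum_{j\ge0}l_j=0$. Hence $\cA_0=-\sum l_j\cdot\nabla_{\eta_j}$ commutes with $\omega$. The rest of $\cA$ is
\begin{equation}\label{AA0}
\cA-\cA_0=\sum_k(J_k-1)\big(a^*(Tm_k)a(m_k)-a^*(m_k)a(Tm_k)\big).
\end{equation}
Changing one frequency from $\eta_*$ to $\eta_*'$ multiplies $\omega$ by $1+O(\la\eta_*\ra\la\eta_*'\ra/(R\cN))$. The same domination argument then gives \eqref{bA}.
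\end{proof}

\subsection{The a priori estimate on the field}

Let $\cQ=\dG(Q)$ and $\cM=\omega\cQ\omega$. The operator $\cM$ is self-adjoint, and $\|\cM\|\le C$. Note that
\[
\re\la\psi,\cK\psi\ra=\nu_0\|b_0\psi\|^2+\nu\|S^{1/2}\psi\|^2 .
\]

\begin{prop}\label{key}
There is $R_0\geq2$ such that, for $R_0\le R\le\infty$, $h\le\lambda$, $\nu\le1$ and $\psi\in\cS$,
\[
\tfrac12|\omega\psi|_-^2\le2\re\la\cM\psi,\cK\psi\ra+C\Big(\re\la\psi,\cK\psi\ra+\nu_0\|\psi\|^2+\lambda^2h^2|\cN^3\omega\psi|_+^2\Big).
\]
\end{prop}

\begin{proof}
Put $\varphi=\omega\psi$ and $A=\lambda h|\cN^3\varphi|_+$, so that $\la\cM\psi,\cK\psi\ra=\la\cQ\varphi,\cK_\omega\varphi\ra$. Proposition~\ref{Q}, applied in each variable, gives
\begin{gather*}
\|\cN^{-1}\cQ\varphi\|\le C\|\varphi^\perp\|,\qquad|\cN^{-1}\cQ\varphi|_\pm\le C|\varphi|_\pm,\\
\|S^{1/2}\cN^{-1}\cQ\varphi\|\le C\big(\|S^{1/2}\varphi^\perp\|+\|\varphi^\perp\|\big).
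\end{gather*}

$\bullet$ \emph{The main term.} Operators acting on different variables commute. Hence Proposition~\ref{Q} and \eqref{bA} give
\[
2\re\la\cQ\varphi,\cA_\omega\varphi\ra\ge(1-C/R)|\varphi|_-^2\ge\tfrac34|\varphi|_-^2
\]
when $R_0$ is large.

$\bullet$ \emph{The interaction.} By \eqref{bC}, with $s=1$ for $\cC^+$ and $s=0$ for $\cC^-$, we have $h|\la\cQ\varphi,\cC_\omega^\pm\varphi\ra|\le C|\varphi|_-A$. By \eqref{bD}, \eqref{poinc} and $h\le\lambda$,
\[
h^2|\la\cQ\varphi,\cD_\omega\varphi\ra|\le Ch\|\varphi^\perp\|A\le C|\varphi|_-^{1/2}A^{3/2}.
\]

$\bullet$ \emph{The diffusion.} The commutator $[b_j,\omega]$ is a multiplier bounded by $\omega/(R\cN)$. Thus
\[
\|S^{1/2}\omega\psi'\|\le\|S^{1/2}\cN^{-4}\psi'\|+\tfrac12\|\omega\psi'\| .
\]
With $\psi'=\psi^\perp$ and \eqref{poinc}, this yields
\begin{equation}\label{perp}
\|\varphi^\perp\|+\|S^{1/2}\varphi^\perp\|\le C\big(\|S^{1/2}\psi\|+|\varphi|_-\big).
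\end{equation}
With $\psi'=\cQ\varphi$, it then bounds $\|S^{1/2}\cM\psi\|$ by the right-hand side of \eqref{perp}. Similarly $\|b_0\cM\psi\|\le C(\|b_0\psi\|+\|\psi\|)$. Therefore
\[
|\la\cM\psi,(\nu_0S_0+\nu S)\psi\ra|\le C\big(\re\la\psi,\cK\psi\ra+\nu_0\|\psi\|^2+\nu\|S^{1/2}\psi\|\,|\varphi|_-\big).
\]
We add these bounds and absorb the factors $|\varphi|_-$ by Young's inequality.
\end{proof}

\section{Proof of Theorem~\ref{thm1} (case $N\nu\gg1$)}\label{s4}

\subsection{Functional setting}

Replacing $W$ by $\lambda W$, we may take $\lambda=1$. We fix $R=R_0$. In this section, constants may also depend on $\kappa$, $\tau_*$ and $\phi$.

Let $\psi(t)=e^{-t\cK}\psi_0$, with $\psi_0\in\cS_0$ and $\|\psi_0\|=1$. Then $\|\psi(t)\|\le1$ and $\int_0^\infty\re\la\psi,\cK\psi\ra\,dt\le1/2$. Moreover $2\re\la\cM\psi,\cK\psi\ra=-\frac d{dt}\la\cM\psi,\psi\ra$. We integrate Proposition~\ref{key} in time, using \eqref{plus} and $h^2\le\nu$. With \eqref{perp}, we obtain
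\begin{equation}\label{apriori}
\int_0^{N\tau_*}\Big(|\omega\psi|_-^2+\nu\|\omega\psi^\perp\|^2+\nu\|S^{1/2}\omega\psi^\perp\|^2+\nu_0\|b_0\psi\|^2\Big)dt\le C .
\end{equation}

\subsection{The perturbed test function}

Fix $\tau\le\tau_*$. For $0\le t\le N\tau$, let $\phi_t=e^{-(\tau-t/N)L}\phi$. Define the amplitudes
\[
g_k(v_0)=-iw_kJ_k^{-1}\,(k\cdot\nabla\phi_t)(v_0)\,m(v_0).
\]
Their Schwartz semi-norms decay rapidly in $k$. We introduce three vectors with one excitation,
\[
(Y,\chi,r)=\sum_kg_k(v_0)\,e^{ik\cdot(x_0-x_1)}\,\big(m,\ \chi_k(\hat k\cdot v_0),\ r_k(\hat k\cdot v_0)\big)(v_1),
\]
so that $(-\cA+\nu S)\chi=Y+r$. On such vectors, $\omega^{-1}$ costs one derivative $\nabla_{v_0}+\nabla_{v_1}$, which acts on $\chi_k$ and $r_k$ as $\partial$. Write $\Lambda_1$ for $\Lambda$ acting in $v_1$. Lemma~\ref{corr} gives
\begin{equation}\label{chi}
|\omega^{-1}\chi|_++\|b_0\chi\|+h^{-2}\|\partial_t\chi\|\le C\nu^{-1/2},\qquad\|\Lambda_1^{-1}\omega^{-1}r\|\le C\nu^{2/3}.
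\end{equation}
Our test vector is $\Theta=\phi_t\Omega_h+h\chi$.

\medskip\noindent{\bf Step 1: the equation for $\Theta$.}
The Liouville operator and the $b_j$ annihilate $\sqrt{\mu_N}$. Therefore
\begin{align*}
\cK^*(\phi_t\Omega_h)&=\nu_0(\nabla^*\nabla\phi_t)\Omega_h+i\sum_kw_ke^{ik\cdot x_0}(k\cdot\nabla\phi_t)\big(hJ_k^{-1}\sq(m_{-k})+h^2\tilde\varrho_k\big)\Omega_h\\
&=h^2\kappa(\nabla^*\nabla\phi_t)\Omega_h-hY+h^2Y_1 .
\end{align*}
By Lemma~\ref{eq}, $Y_1$ is bounded in $\cS$. It is odd under $\sigma$, so $Y_1=Y_1^\perp$.

We now compute $\cC^-\chi$. We use \eqref{moments} with $y=\hat k\cdot v_0$, and $n_{-k}=\frac12|k|u\,m_{-k}$. Up to $O(\nu)$ in $L^2$, the component without excitation is
\begin{multline}\label{LBcomp}
i\sum_k\frac{w_k}{J_k}\Big(-\hat k\cdot\nabla(g_k\hat c_k)+\frac12(y\hat c_k-i)g_k\Big)\\
=\sum_k\frac{w_k^2}{1+w_k}\Big(\nabla^*\big(\hat k\,\hat c_k\,k\cdot\nabla\phi_t\big)-\frac i2k\cdot\nabla\phi_t\Big)m=\nabla^*(D\nabla\phi_t)\,m .
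\end{multline}
In the last equality we paired $k$ with $-k$, and used $\hat c_{-k}(-y)=\overline{\hat c_k(y)}$ and \eqref{rec}.

The rest of $\cC^-\chi$, which we call $Y_2$, comes from $\tilde F_{-k}-F_{-k}$ and $\tilde\varrho_k-\varrho_k$ acting on the vacuum. These operators create two excitations of total wave vector $-k\ne0$. Hence $Y_2=Y_2^\perp$, and $Y_2$ is bounded in $\cS$ by \eqref{moments}.

Since $\partial_t\phi_t=h^2L\phi_t$, we conclude that
\begin{equation}\label{resid}
(\cK^*-\partial_t)\Theta=hr-h^2\cC^+\chi+h^2(Y_1+Y_2)+h\nu_0S_0\chi+h^2Y_3,
\end{equation}
where
\[
Y_3=\nabla^*(D\nabla\phi_t)(\Omega_0-\Omega_h)-h\cD\chi-h^{-1}\partial_t\chi+O(\nu).
\]
By Lemma~\ref{eq}, \eqref{bD} and \eqref{chi}, $\|Y_3\|\le C(h\nu^{-1/2}+\nu)$.

\medskip\noindent{\bf Step 2: the errors.}
We pair \eqref{resid} with $\psi(t)$ and integrate over $[0,N\tau]$, an interval of length at most $Ch^{-2}$. In each term we use the Cauchy--Schwarz inequality in time, \eqref{apriori} and \eqref{chi}.

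\smallskip
\underline{Estimation of the term $\cC^+\chi$.} This is the term which couples to higher correlations. By \eqref{bC},
\[
h^2\int|\la\omega^{-1}\chi,\cC^-_\omega\omega\psi\ra|\,dt\le Ch^2\nu^{-1/2}\int|\omega\psi|_-\,dt\le Ch\nu^{-1/2}.
\]

\underline{Estimation of the term $r$.} Since $r=r^\perp$ and $\|\Lambda f\|\le C(\|f\|+\|bf\|)$,
\[
h\int|\la r,\psi\ra|\,dt\le Ch\nu^{2/3}\int\big(\|\omega\psi^\perp\|+\|S^{1/2}\omega\psi^\perp\|\big)dt\le C\nu^{1/6}.
\]

\underline{Estimation of the other terms.} We have
\[
h^2\int|\la Y_1+Y_2,\psi\ra|\,dt\le Ch^2\int\|\omega\psi^\perp\|\,dt\le Ch\nu^{-1/2}
\]
and
\[
h\nu_0\int\|b_0\chi\|\,\|b_0\psi\|\,dt\le C(\nu_0/\nu)^{1/2}\le Ch\nu^{-1/2}.
\]
The term $Y_3$ contributes at most $C(h\nu^{-1/2}+\nu)$.

\subsection{Conclusion of the proofs of Theorem~\ref{thm1} and Corollary~\ref{cor}}

We have $\frac d{dt}\la\Theta,\psi\ra=-\la(\cK^*-\partial_t)\Theta,\psi\ra$ and $h\|\chi\|\le Ch\nu^{-1/2}$. Hence
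\[
\big|\big\la e^{-N\tau\cK^*}(\phi\,\Omega_h)-(e^{-\tau L}\phi)\Omega_h,\psi_0\big\ra\big|\le C\big(h\nu^{-1/2}+\nu^{1/6}\big).
\]
Taking the supremum over $\psi_0$ proves Theorem~\ref{thm1}.

We turn to the corollary. Both semi-groups are contractions, so the convergence extends to every $\phi\in L^2(M)$, locally uniformly in $\tau$. The Markov property then gives the convergence of the finite-dimensional laws.

Since $(P_t^N)^*=\sigma P_t^N\sigma$, the law of the system at time $t$ is $(\sigma P_t^Ng)\mu_N$. Thus $\|f_N(N\tau)-f(\tau)\|_{L^1}\le\|P_{N\tau}^Ng-e^{-\tau L}g\|_{L^2(\mu_N)}$. For $\tau\ge\tau_*$, this is at most
\[
\|P^N_{N\tau_*}g-e^{-\tau_*L}g\|_{L^2(\mu_N)}+2\|e^{-\tau_*L}g-1\|_{L^2(M)} .
\]
Under the spanning condition, $D(v)$ is positive definite for all $v$. The kernel of the self-adjoint operator $L$ then consists of the constants, so the last term tends to $0$ as $\tau_*\to\infty$. This proves the remaining assertions. \qed

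\section{Proof of Theorem~\ref{thm2} (case $N\nu=\kappa$)}\label{s5}

\subsection{Functional setting}

Here $\nu=\nu_0=\kappa/N$ and $R=\infty$. Note that $\lambda h=\delta\sqrt\nu$. The symbol $o(1)$ refers to $N\to\infty$ with $\lambda$ and $\kappa$ fixed, and constants do not depend on $\delta\le1$. Let
\[
\|\psi\|_X^2=|\psi|_-^2+\nu|\psi|_+^2,
\]
and let $\|\cdot\|_{X^*}$ be the dual norm.

Put $\theta=v_0^\alpha\Omega_0$. Scalar quantities which are quadratic in $\theta$ are summed over $1\le\alpha\le d$. With $\psi=\sqrt\nu(\nu+\cK)^{-1}\theta$, Lemma~\ref{eq} gives
\[
\Gamma_N(\kappa)=\sqrt\nu\la\psi,\theta\ra+o(1).
\]
By accretivity, $\sqrt\nu\|\psi\|$, $\nu^{-1/2}\|\cK\psi\|$ and $\re\la\psi,\cK\psi\ra$ are bounded. Proposition~\ref{key} and \eqref{plus} extend from the core $\cS_0$ to the domain of $\cK$. They give
\begin{equation}\label{psiX}
\|\cN^{-4}\psi\|_X\le C .
\end{equation}

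We introduce the free resolvent and the leading part of the interaction:
\[
G=\big(\nu(1+S_0+S)-\cA_0\big)^{-1},\qquad\cC_0^+=-i\sum_k\hat W_k\big(a^*(m_{-k})F_k+a^*(n_k)\varrho_k\big).
\]
Let $\cC_0^-=(\cC_0^+)^*$ and $\cV=\sqrt\nu(\cC_0^+-\cC_0^-)$. Define $\cR$ by
\[
\nu+\cK^*=G^{-1}-\delta\cV-\cR .
\]
The operator $G$ preserves the number of excitations and, in each sector, the Schwartz class. Moreover $G^*=\sigma G\sigma$.

\begin{lemm}\label{X}
On vectors with at most eight excitations,
\[
\|G\|_{X^*\to X}\le C,\qquad\|\cV\|_{X\to X^*}\le C,\qquad\|\cR\|_{X\to X^*}\le C\lambda+o(1).
\]
\end{lemm}

\begin{proof}
Let $\varphi=G^*f$. The energy identity gives $\nu|\varphi|_+^2\le C|\la\varphi,f\ra|$. Proposition~\ref{key} for the zero potential gives $|\varphi|_-^2\le C(|\la\cM\varphi,f\ra|+|\la\varphi,f\ra|)$. Since $\cM$ is bounded on $X$, the first claim follows. The second is proved as \eqref{bC}.

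The operator $\cR$ is made of $\cA-\cA_0$, $h(\cC^\pm-\lambda\cC_0^\pm)$ and $h^2\cD$. The first has norm $O(\lambda)$, by \eqref{AA0} and \eqref{ann}. The operators $\cC^\pm-\lambda\cC_0^\pm$ satisfy \eqref{bC} with $\lambda^2$ in place of $\lambda$, so they contribute $O(\lambda\delta)$.

Finally, $\cD$ anticommutes with $\sigma$, so it has no matrix element between vectors independent of the positions. It is skew-symmetric, and \eqref{bD} and \eqref{poinc} give
\[
|\la\varphi',\cD\varphi\ra|\le C\big(\|\varphi'^\perp\|\,|\varphi|_++|\varphi'|_+\|\varphi^\perp\|\big)\le C\nu^{-3/4}\|\varphi'\|_X\|\varphi\|_X .
\]
Since $h^2\nu^{-3/4}\to0$, the proof is complete.
\end{proof}

\subsection{The fixed point iteration}

We have $G\theta=G^*\theta=\theta/(2\nu)$. Consider the Picard iterate
\[
\Theta=\sum_{j=0}^4(\delta G\cV)^j\frac\theta{2\sqrt\nu}.
\]
By Lemma~\ref{X}, the vector $(\nu+\cK^*)\Theta-\sqrt\nu\theta$ is $O(\delta^5+\lambda)+o(1)$ in $X^*$. It has at most eight excitations. We pair it with $\psi$ and use \eqref{psiX}, which gives $\Gamma_N=\sqrt\nu\la\theta,\Theta\ra$ with the same error. The terms with $j$ odd vanish, because $\cV$ changes the parity of $\cN$. With $\xi=G\cC_0^+\theta$, we obtain
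\begin{equation}\label{dyson}
\Gamma_N(\kappa)=\frac d2-\frac{\delta^2}4\la\theta,\cC_0^-\xi\ra+\frac{\delta^4}4\la\sigma\cV\xi,G\cV\xi\ra+O(\delta^5+\lambda)+o(1).
\end{equation}

Let $D_0$ be given by \eqref{defD} with $\hat W_k$ in place of $w_k$ and $1$ in place of $\varepsilon_k$. Then $\lambda^{-2}D=D_0+O(\lambda)$ uniformly in $v$. Let $B=b^*D_0b$. The operator $\tilde B=(1+S_0)^{-1/2}b^*Db\,(1+S_0)^{-1/2}$ is bounded and non-negative, and
\begin{equation}\label{Gam}
\begin{aligned}
\Gamma(\kappa)&=\frac12\la\theta,\kappa(\kappa+\tilde B)^{-1}\theta\ra\\
&=\frac d2-\frac{\delta^2}4\la\theta,B\theta\ra+\frac{\delta^4}4\la B\theta,(1+S_0)^{-1}B\theta\ra+O(\delta^6+\lambda).
\end{aligned}
\end{equation}
Thus \eqref{expan} follows from the next result.

\begin{prop}\label{echo}
As $\nu\to0$,
\[
\la\theta,\cC_0^-\xi\ra\to\la\theta,B\theta\ra,\qquad\la\sigma\cV\xi,G\cV\xi\ra\to\la B\theta,(1+S_0)^{-1}B\theta\ra+\mathsf e(W).
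\]
\end{prop}

\begin{proof}
By \eqref{ann} and the bound on $G$, both quantities come from multilinear forms in $W$ which are bounded for the norm $\sum|k||\hat W_k|$, uniformly in $\nu$. The claimed limits are continuous for this norm. We may therefore assume that $W$ is a trigonometric polynomial.

\medskip\noindent{\bf Step 1: approximation of $\xi$.}
Write $\mathbf m=m(v_0)m(v_1)$ and $\beta_k(t)=e^{-\frac23\nu|k|^2t^3}$, and set
\[
\xi_0=-i\sum_k\hat W_kk^\alpha\int_0^\infty\beta_k(t)\,e^{ik\cdot(x_0-x_1+t(v_0-v_1))}\,\mathbf m\,dt,\qquad\xi_1=\tfrac12W(x_0-x_1)\,v_0^\alpha\,\mathbf m .
\]
A direct computation gives
\[
\cC_0^+\theta=-i\sum_k\hat W_kk^\alpha e^{ik\cdot(x_0-x_1)}\mathbf m+\cA_0\xi_1 .
\]
We integrate by parts as in Lemma~\ref{corr}, now with two diffusing velocities. We find $G^{-1}(\xi_0-\xi_1)=\cC_0^+\theta+r$, with $\|\Lambda_1^{-1}r\|\le C\nu^{2/3}$. Hence $\|r\|_{X^*}\le C\nu^{1/6}$, and by Lemma~\ref{X} we may replace $\xi$ by $\xi_0-\xi_1$.

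The vector $\cC_0^-\xi_1$ is odd and has no excitation, so it vanishes. By \eqref{ann}, $\sqrt\nu\,\cC_0^+\xi_1\to0$ in $X^*$. So $\xi_1$ may be dropped. The computation \eqref{LBcomp}, with $J=1$ and $2\nu$ in place of $\nu$, gives $\cC_0^-\xi_0=B\theta+O(\nu)$. This proves the first limit. It also shows that the sector without excitation contributes $\la B\theta,(1+S_0)^{-1}B\theta\ra$ to the second.

It remains to study $\sqrt\nu\,\cC_0^+\xi_0$, which has two excitations. The terms where no derivative falls on the phase have the form $\sqrt\nu\,a^*(\Pi f)\xi'$, with $f$ elementary and $\|\xi'\|\le C\nu^{-1/3}$. They tend to $0$ in $X^*$. We are left with $\nu\la\sigma\Xi,G\Xi\ra$, where
\begin{multline*}
\Xi=-i\sum_{k,q}\hat W_k\hat W_qk^\alpha(k\cdot q)\,a^*(m_{-q})\big(e^{iq\cdot x_0}-e^{iq\cdot x_1}\big)\\
\times\int_0^\infty t\,\beta_k(t)\,e^{ik\cdot(x_0-x_1+t(v_0-v_1))}\,\mathbf m\,dt .
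\end{multline*}
The vector $\sigma\Xi$ is given by the same formula, with $+i$ in front and $-t$ in the phase. We denote its variables by $k',q',t'$.

\medskip\noindent{\bf Step 2: reduction to Gaussian integrals.}
The operator $G$ is the Laplace transform at $\nu$ of the free semi-group, which acts on each particle by
\[
e^{il\cdot x+i\eta\cdot v}m\longmapsto e^{-\nu\int_0^s|\eta(s')|^2ds'}e^{il\cdot x+i\eta(s)\cdot v}m .
\]
Here $\eta(s)=e^{-\nu s}\eta+\tilde s\,l$ and $\tilde s=(1-e^{-\nu s})/\nu$. Moreover
\[
\la e^{il'\cdot x+i\eta'\cdot v}m,e^{il\cdot x+i\eta\cdot v}m\ra=\mathbf 1_{l=l'}\,e^{-|\eta-\eta'|^2/2}.
\]
Hence $\nu\la\sigma\Xi,G\Xi\ra$ is a finite sum of terms
\begin{equation}\label{coef}
\mp\hat W_k\hat W_{k'}\hat W_q\hat W_{q'}\,(k\cdot k')(k\cdot q)(k'\cdot q')\,I,
\end{equation}
where, with $\Delta_j=\eta_j(s)-\eta_j'$,
\[
I=\nu\int_{\R_+^3}tt'\beta_k(t)\beta_{k'}(t')\exp\Big(-\nu s-\sum_{j=0}^2\Big(\nu\int_0^s|\eta_j|^2+\frac{|\Delta_j|^2}2\Big)\Big)\,ds\,dt\,dt' .
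\]
The sign is $-$ if we pick the same position in the two factors $e^{iq\cdot x_0}-e^{iq\cdot x_1}$ and $e^{iq'\cdot x_0}-e^{iq'\cdot x_1}$, and $+$ otherwise. The excitations of $\Xi$ are paired with those of $\sigma\Xi$ in one of two ways, and paired wave vectors must agree.

Label by $2$ the excitation $m_{-q}$ of $\Xi$, so that $\eta_2(s)=-\tilde sq$. For $s\ge1/\nu$ its damping factor is at most $e^{-c/\nu^2}$, and this region is negligible. For $s\le1/\nu$, $\tilde s$ is comparable to $s$, and $\tilde t=e^{-\nu s}t$ is comparable to $t$. In this region $I=O(\nu)$ whenever
\begin{equation}\label{nonres}
|\Delta_0|+|\Delta_1|+|\Delta_2|\ge c(s+t+t').
\end{equation}

\underline{Crossed pairing.} Here $m_{-q}$ is not paired with $m_{-q'}$. Then $q'\in\{k,k-q\}$, $q\in\{k',k'-q'\}$, and
\[
\Delta_1=-\tilde tk-\tilde sq',\qquad\Delta_2=-\tilde sq-t'k' .
\]
If $q'=k$, then $\Delta_1$ controls $s+t$, after which $\Delta_2$ controls $t'$. The case $q=k'$ is symmetric. Otherwise $k=k'=q+q'$, and $\Delta_1+\Delta_2=-(\tilde t+\tilde s+t')k$. So \eqref{nonres} always holds.

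\underline{Direct pairing.} Here $q'=q$, and
\[
\Delta_0=\tilde tk+t'k'+\tilde sl_0,\qquad\Delta_1=-\tilde tk-t'k'+\tilde sl_1,\qquad\Delta_2=-\tilde sq .
\]
Thus \eqref{nonres} holds unless $k'\in(-\infty,0)k$. Terms with the sign $-$ require $k'=k$, and are negligible. For each pair $k,k'$ of opposite directions, two terms with the sign $+$ remain:
\[
q=k'-k,\ (l_0,l_1)=(k',-k)\qquad\text{and}\qquad q=k-k',\ (l_0,l_1)=(k,-k').
\]

\medskip\noindent{\bf Step 3: the echo.}
For these two terms, $|q|=|k|+|k'|$. With $y=|k|\tilde t-|k'|t'$,
\[
\frac12\sum_j|\Delta_j|^2=\Big(y+\frac{\tilde s}2(|k|-|k'|)\Big)^2+\frac34\tilde s^2|q|^2 .
\]
We use the variables $s$, $y$ and $z=\nu^{1/3}|k|t$. For $s\le1/\nu$ the integrand is at most $Cz(z+|y|)e^{-c(z^3+y^2+s^2)}$. At fixed $(s,y,z)$, the terms $\nu s$ and $\nu\int_0^s|\eta_j|^2$ tend to $0$. By dominated convergence,
\[
I\to\frac{\sqrt\pi}{|k|^2|k'|^2}\int_0^\infty z^2e^{-\frac{2|q|z^3}{3|k||k'|}}\,dz\int_0^\infty e^{-\frac34s^2|q|^2}ds=\frac\pi{2\sqrt3\,|k||k'||q|^2}.
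\]
In \eqref{coef} we have $(k\cdot k')(k\cdot q)(k'\cdot q)=|k|^2|k'|^2|q|^2$. The two terms together therefore converge to
\[
\frac\pi{\sqrt3}\,|k||k'|\,\hat W_k\hat W_{k'}\hat W_{k-k'}^2 .
\]
Changing $k'$ into $-k'$ and summing gives $\mathsf e(W)$.
\end{proof}

\subsection{Conclusion of the proof of Theorem~\ref{thm2}}

Assume $\mathsf e(W)>0$, and let $C$ be the constant in \eqref{expan}. Fix $0<\delta\le1$ with $C\delta\le\mathsf e(W)/16$, and let $\lambda$ satisfy $C\lambda\le\delta^4\mathsf e(W)/16$. For $\kappa_1=\lambda^2/\delta^2$ we then have
\begin{equation}\label{gap}
\liminf_{N\to\infty}\Gamma_N(\kappa_1)>\Gamma(\kappa_1).
\end{equation}

We reach the other values of $\kappa$ by analyticity. Let $\mathcal L$ be the skew-adjoint Liouville operator of the Hamiltonian flow, conjugated by $U$, and let $\theta_h=v_0^\alpha\Omega_h$. Then
\[
\Gamma_N(\kappa)=\kappa\big\la\theta_h,\big(\kappa(1+S_0+S)+N\mathcal L\big)^{-1}\theta_h\big\ra .
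\]
If we replace $\mathcal L$ by its bounded truncation $\mathcal L\mathbf 1_{|\mathcal L|\le j}$, this expression is holomorphic in $\{\re\kappa>0\}$ and bounded by $d|\kappa|/\re\kappa$. For real $\kappa$ it tends to $\Gamma_N(\kappa)$ as $j\to\infty$, since the generators converge on the core $\cS_0$. By Vitali's theorem, $\Gamma_N$ extends holomorphically to the half-plane, with the same bound. By \eqref{Gam}, $\Gamma$ is holomorphic there as well.

If $\kappa$ is admissible, then by linearity and density $\la g,P^N_{N\tau}\phi\ra\to\la g,e^{-\tau L}\phi\ra$ for all $g,\phi\in L^2(M)$. Dominated convergence gives $\Gamma_N(\kappa)\to\Gamma(\kappa)$. If the admissible values accumulated in $(0,\infty)$, Vitali's theorem would give $\Gamma_N\to\Gamma$ on the whole half-plane. This contradicts \eqref{gap}. \qed

\end{document}
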